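# Reversing DLA in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Diffusion Limited Aggregation (DLA) on $\mathbb Z^2$ and prove that its history can be read off the final aggregate. There is $\gamma>0$ such that almost surely, for all large $n$ and every $j$, the last $j$ of the first $n$ particles coincide, up to $n^{1-\gamma}$ sites, with the $j$ sites of the aggregate that maximize the product of their mutual distances. To the same accuracy they are the first $j$ sites removed by diffusion limited erosion, so erosion runs DLA backwards. We also find the optimal precision with which the age of a particle can be recovered. Finally, we show that Kesten's bound $n^{2/3}$ holds in every wedge, which disproves a conjecture of Procaccia, Rosenthal and Zhang.

**Contents.** 1. Introduction. 2. Discussion and open problems. 3. Formal definitions. 4. Proof of Theorems 1–3. 5. A discrete Makarov estimate. Appendix A. Growth rate in a wedge.

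## 1. Introduction

Witten and Sander [WS81] proposed Diffusion Limited Aggregation (DLA) as a model for clusters that grow by capturing diffusing particles. On $\mathbb Z^2$ one starts from $A_0=\{0\}$ and sets $A_{n+1}=A_n\cup\{a_{n+1}\}$, where $a_{n+1}$ is the first site adjacent to $A_n$ visited by a simple random walk coming from infinity (see Section 3). We write $|x|$ for the Euclidean norm and $R_n=\max_{x\in A_n}|x|$.

The process is believed to remain random on every scale. In this paper we show that it obeys a law of large numbers when time is run backwards. Suppose we are shown the set $A_n$, with no record of the origin or of the order of arrival, and are asked to find $A_m$. Here are two rules.

* **The Fekete rule.** Choose $F\subset A_n$ with $|F|=n-m$ so as to maximize
$$\prod_{\{x,y\}\subset F,\ x\ne y}|x-y|,$$
and return $A_n\setminus F$.

* **Erosion.** Send $n-m$ new random walks from infinity, one after the other. Each deletes the first site of $A_n$ that it meets among those not yet deleted. Return what is left.

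We call the output of either rule a *reconstruction of $A_m$ from $A_n$*. Like $A_m$, it has $m+1$ sites. Our main result is that both rules are correct on almost every site.

**Theorem 1.** *There is $\gamma>0$ such that almost surely, for all sufficiently large $n$, all $0\le m\le n$ and every reconstruction $E$ of $A_m$ from $A_n$,*
$$|E\,\triangle\, A_m|\le n^{1-\gamma}.$$

Much earlier stages can also be recovered, in a macroscopic sense.

**Theorem 2.** *There is $C<\infty$ such that almost surely, for all sufficiently large $n$ and all $0\le m\le n$, every reconstruction $E$ of $A_m$ from $A_n$ lies within distance $C(m^{2/3}+\log^2n)$ of the origin. Moreover, for all $\varphi\in C_c^2(\mathbb R^2)$, $z\in\mathbb R^2$ and $r\ge1$,*
$$\Big|\sum_{x\in E}\varphi\Big(\frac{x-z}{r}\Big)-\sum_{x\in A_m}\varphi\Big(\frac{x-z}{r}\Big)\Big|\le C_\varphi\,(m^{2/3}+\log^2n)\log n .$$

The right hand side is $o(m)$ as soon as $m/\log^3n\to\infty$. The case $m=0$ locates the seed: the last site to survive erosion is within $C\log^2n$ of it.

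Next we determine how precisely a single particle can be dated. An *estimator* is any real function $T(S,x)$ of a finite set $S$ and a site $x\in S$.

**Theorem 3.** *Fix $\varepsilon\in(0,1)$.*

*(a) For some estimator, $\mathbb E\,\#\{1\le k\le n:|T(A_n,a_k)-k|>R_k^{1+\varepsilon}\}=o(n)$.*

*(b) For every estimator, $\mathbb E\,\#\{1\le k\le n:|T(A_n,a_k)-k|\le R_k^{1-\varepsilon}\}=o(n)$.*

Thus, if $R_n=n^{\beta+o(1)}$, the growth exponent $\beta$ is also the exponent of the best possible dating error.

Theorems 1 and 3(a) rest on an estimate of Makarov type. For finite $B\subset\mathbb Z^2$, let $\mathcal H_B$ be the harmonic measure of $B$ from infinity. Let $\tau_B^+=\inf\{t\ge1:S_t\in B\}$, where $(S_t)$ is a simple random walk, and put
$$D_B(x)=\mathbf E^x|S_{\tau_B^+}-x| .$$

**Theorem 4.** *For every $\varepsilon\in(0,1)$ there are $c,C\in(0,\infty)$ such that every finite connected $B\ni0$ with $R=\max_{x\in B}|x|\ge1$ satisfies*
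$$\mathcal H_B\big(\{x\in B:\ 1+D_B(x)>R^{1+\varepsilon}\mathcal H_B(x)\}\big)\le CR^{-c}.$$

## 2. Discussion and open problems

Few theorems are known for planar DLA. Kesten [Kes87a] proved that for some constant $C$, almost surely
$$R_n\le Cn^{2/3}\quad\text{for all large }n, \tag{1}$$
and Losev and Smirnov [LS23] gave a second proof. Eberz-Wagner [EW99] showed that the aggregate has infinitely many holes. Recently Dembo and Junge [DJ26] showed that its edge boundary has linear size. To our knowledge, Theorems 1 and 2 are the first results that identify the aggregate to leading order as an explicit function of a later aggregate.

Several ideas used here come from earlier work.

* DLA and erosion were proposed as lattice versions of the unstable and stable directions of Hele-Shaw flow by Paterson [Pat84]; see also [MD86]. Smooth Hele-Shaw flows are reversible and conserve harmonic moments [Ric72].
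* The martingales of Lemma 4.1 are discrete forms of these moments. Such martingales are used for internal DLA in [JLS12] and for DLA in [DJ26].
* Internal DLA converges to the solution of an obstacle problem [LP10]. The Fekete rule is a problem of that kind posed on $A_n$, namely a discrete form of the constrained equilibrium problem of [Rak96, DS97].
* Theorem 4 is a variant of Lawler's discrete version [Law93] of Makarov's theorem [Mak85]. Like Lawler, we compare the walk with Brownian motion.

Conservation of moments only controls the mass on large scales. Theorem 1 concerns individual sites, and an eroding walker is free to delete an old particle before its descendants. Such mistakes are rare because of a gap between two exponents: harmonic measure lives on about $R_n$ sites, whereas by (1) the aggregate has at least $cR_n^{3/2}$.

Our starting point was the work of Procaccia, Rosenthal and Zhang [PRZ18] on DLA in the wedge $W_{\theta_1,\theta_2}$. This is the subgraph of $\mathbb Z^2$ induced by the closed sector between the angles $-\pi/2\le\theta_1<\theta_2\le\pi/2$. They ask about the growth rate and the number of arms, and their Conjecture 2 predicts that the growth exponent tends to $1$ as $\theta_2-\theta_1\to0$. This is false.

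**Theorem 5.** *For every wedge there is $C<\infty$ such that DLA in the wedge almost surely satisfies $\operatorname{diam}(A_n)\le Cn^{2/3}$ for all large $n$.*

The proof, in Appendix A, combines the method of [LS23] with a resistance estimate in the wedge. It is independent of the rest of the paper.

We do not improve the exponent in (1), we give no nontrivial lower bound on $R_n$, and we do not settle the one-arm conjecture of [PRZ18]. Our results raise two further questions.

**Question 1.** Does erosion undo DLA, up to $o(n)$ sites, on $\mathbb Z^d$ for $d\ge3$? Makarov's theorem is not available there.

**Question 2.** Can $A_m$ be recovered from $A_\infty=\bigcup_nA_n$? The powers of $\log n$ in Theorem 2 prevent us from letting $n\to\infty$.

## 3. Formal definitions

For $A\subset\mathbb Z^2$, let $\overline A$ consist of $A$ and its neighbours. For finite nonempty $B$, the limit
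$$\mathcal H_B(y)=\lim_{|z|\to\infty}\mathbf P^z(S_{\tau_B^+}=y)$$
exists and is a probability measure on $B$ [LL10, Proposition 6.6.1]. Given $A_0,\dots,A_k$, the particle $a_{k+1}$ has law $\mathcal H_k:=\mathcal H_{\overline A_k}$. We write $t(a_k)=k$ for the arrival time.

Erosion of $A_n$ is the chain $E_n=A_n$, $E_{j-1}=E_j\setminus\{b_j\}$, where $b_j$ has conditional law $\mathcal H_{E_j}$. Its reconstruction of $A_m$ is $E_m$. The erosions for different $n$ may be coupled arbitrarily.

Let $\Delta f(x)=\frac14\sum_{y\sim x}f(y)-f(x)$. The potential kernel $\mathfrak a$ is even and satisfies $\mathfrak a(0)=0$, $\Delta\mathfrak a=\delta_0$ and, for a constant $\kappa$,
$$\mathfrak a(x)=\tfrac2\pi\log|x|+\kappa+O(|x|^{-2}) \tag{2}$$
[LL10, Theorem 4.4.4]. For a finitely supported signed measure $\nu$, put
$$U_\nu(z)=\sum_y\nu(y)\,\mathfrak a(z-y),$$
so that $\Delta U_\nu=\nu$. We identify a set with its counting measure, and use three standard facts.

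**(P1)** If $\nu$ has total mass zero, then $U_\nu$ tends to zero at infinity. This follows from (2).

**(P2)** If $\nu\ge0$ is nonzero, then $U_\nu$ attains its minimum on the support of $\nu$. Indeed, it is harmonic elsewhere and tends to $+\infty$.

**(P3)** $U_{\mathcal H_B}$ equals its minimum at every point of $B$. Indeed, for $x,x'\in B$ the function $\mathfrak a(\cdot-x)-\mathfrak a(\cdot-x')$ is harmonic off $B$ and vanishes at infinity. By optional stopping its $\mathcal H_B$-mean is zero. Hence $U_{\mathcal H_B}$ is constant on $B$, and (P2) applies.

Write $G_k=U_{\mathcal H_k}-U_{\mathcal H_k}(0)$ and $D_k=D_{\overline A_k}$. Then $G_k\ge0$, and $G_k=0$ on $\overline A_k$. By (2) there is an absolute constant $C_0\ge1$ such that
$$G_k(x)\ge1\qquad\text{if }|x|\ge C_0(R_k+1). \tag{3}$$
The constants $c,C$ may change from line to line and may depend on $\varepsilon$.

## 4. Proof of Theorems 1–3

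In this section we take Theorem 4 for granted. We first show that $A_m$ and its reconstructions approximately solve the same obstacle problem. We then compare any approximate solution with the true history.

### 4.1. The potential of the noise

**Lemma 4.1.** *Let $n\ge2$. Let $x_1,\dots,x_n$ be distinct random sites adapted to a filtration $(\mathcal F_j)$, and suppose the conditional law $\nu_j$ of $x_j$ given $\mathcal F_{j-1}$ has finite support. With probability at least $1-n^{-2}$, all the functions*
$$\sum_{j=k+1}^{l}\big(\mathfrak a(\cdot-x_j)-U_{\nu_j}\big),\qquad 0\le k\le l\le n,$$
*are $C\log n$-Lipschitz on $[-n-1,n+1]^2\cap\mathbb Z^2$, where $C$ is an absolute constant.*

*Proof.* Fix an edge $\{z,z'\}$ and let $\psi(y)=\mathfrak a(z-y)-\mathfrak a(z'-y)$. By (2), $|\psi(y)|\le C/(1+|z-y|)$. Since the $x_j$ are distinct,
$$\sum_{j\le n}\psi(x_j)^2\le C\log n .$$
Let $M_l=\sum_{j\le l}(\psi(x_j)-\nu_j(\psi))$, and fix a constant $\lambda>0$ with $\lambda\|\psi\|_\infty\le\frac12$. We have $e^{u-u^2}\le1+u$ for $|u|\le\frac12$. Hence both processes
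$$\exp\Big(\pm\lambda M_l-\lambda^2\sum_{j\le l}\psi(x_j)^2\Big)$$
are supermartingales. The maximal inequality gives $\max_{l\le n}|M_l|\le C\log n$ with probability at least $1-n^{-10}$. A union bound over the edges of the box finishes the proof. ∎

Set $\Lambda=C_1\log n$, where $C_1$ is a large absolute constant. For $0\le k\le n$ define $V_k$ by
$$U_{A_n\setminus A_k}=V_k+\sum_{j=k}^{n-1}U_{\mathcal H_j}. \tag{4}$$
Let $\mathcal L_n$ be the event that every $V_k$ is $\Lambda$-Lipschitz on $\overline A_n$. By Lemma 4.1, $\mathbb P(\mathcal L_n)\ge1-n^{-2}$.

### 4.2. Balanced sets

Call $E\subset A_n$ *balanced* if
$$U_{A_n\setminus E}(x)-U_{A_n\setminus E}(y)\le\Lambda(1+|x-y|)\qquad\text{for all }x\in E,\ y\in\overline A_n. \tag{5}$$

**Lemma 4.2.** *On $\mathcal L_n$, every $A_m$ with $m\le n$ is balanced. With probability at least $1-n^{-2}$, every reconstruction from $A_n$ is balanced.*

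*Proof.* By (P3), each $U_{\mathcal H_j}$ with $j\ge m$ is minimal at every $x\in A_m$. So (4) gives the first claim.

For erosion, apply Lemma 4.1 to $b_n,\dots,b_1$. With probability at least $1-n^{-2}$, for every $m$ the potential $U_{A_n\setminus E_m}$ differs from $\sum_{j>m}U_{\mathcal H_{E_j}}$ by a function that is $\Lambda$-Lipschitz on $\overline A_n$. Each term of this sum is minimal on $E_m$, which gives (5).

Now let $F$ be chosen by the Fekete rule. We may assume $F\neq\emptyset$. Put $\ell(z)=\sum_{u\in F\setminus\{z\}}\log|z-u|$. By (2), uniformly in $z$,
$$U_F(z)=\tfrac2\pi\ell(z)+\kappa|F|+O(\log n).$$
Replacing $u\in F$ by $x\in A_n\setminus F$ cannot increase the product of distances, so $\ell(x)-\log|x-u|\le\ell(u)$. Therefore
$$U_F(x)\le\min_FU_F+C\log n .$$
By (P2), the minimum over $F$ is the minimum over $\mathbb Z^2$, and (5) follows. ∎

### 4.3. Comparison with the true history

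**Lemma 4.3.** *Assume $\mathcal L_n$, and let $E$ be balanced with $|E|=m+1$. If $m\le k<n$ and $x\in E\setminus A_k$, then*
$$(k-m)\big(\mathcal H_k(x)+G_k(x)\big)\le2\Lambda\big(1+D_k(x)\big).$$

*Proof.* Consider
$$f=U_{A_n\setminus A_k}-U_{A_n\setminus E}+(k-m)U_{\mathcal H_k}.$$
The total mass of $\Delta f$ is $(n-k)-(n-m)+(k-m)=0$, so $f$ is bounded by (P1). Off $A_k$ we have
$$\Delta f=\mathbf 1_E+(k-m)\mathcal H_k\ge0 .$$
Run a simple random walk from $x$ until $\tau=\tau^+_{\overline A_k}$, which is finite by recurrence. Up to that time $f(S_t)$ is a bounded submartingale. Keeping the drift of the first step gives
$$\mathbf E^xf(S_\tau)-f(x)\ge(k-m)\mathcal H_k(x). \tag{6}$$

Now let $y\in\overline A_k$. We bound the increments from $x$ to $y$ of the three terms of $f$.

* Every $U_{\mathcal H_j}$ with $j\ge k$ is minimal at $y$. By (4), the first increment is at most $\Lambda|x-y|$.
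* By (5), the second is at most $\Lambda(1+|x-y|)$.
* The third equals $-(k-m)G_k(x)$.

Hence
$$f(y)-f(x)\le2\Lambda(1+|x-y|)-(k-m)G_k(x).$$
Take $y=S_\tau$ and compare with (6). ∎

Call the particle $a_{k+1}$ *$\varepsilon$-good* if
$$1+D_k(a_{k+1})\le(R_k+1)^{1+\varepsilon}\,\mathcal H_k(a_{k+1}),$$
and *$\varepsilon$-bad* otherwise. The set $\overline A_k$ is connected, and its radius lies between $c\sqrt{k+1}$ and $R_k+1$. By Theorem 4, the conditional probability that $a_{k+1}$ is bad is at most $C(k+1)^{-c}$. Azuma's inequality and the Borel–Cantelli lemma then give $c'=c'(\varepsilon)>0$ such that almost surely, for all large $n$,
$$\#\{1\le k\le n:a_k\text{ is }\varepsilon\text{-bad}\}\le n^{1-c'}. \tag{7}$$

**Corollary 4.4.** *Assume $\mathcal L_n$, let $E$ be balanced with $|E|=m+1$, and let $x\in E$.*

*(i) If $x$ is $\varepsilon$-good, then $t(x)\le m+3\Lambda(R_{t(x)}+1)^{1+\varepsilon}$.*

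*(ii) If $k>m+6\Lambda|x|$, then $|x|\le C_0(R_{k\wedge n}+1)$.*

*Proof.* For (i) we may assume $t(x)>m$. Lemma 4.3 with $k=t(x)-1$ gives $k-m\le2\Lambda(R_k+1)^{1+\varepsilon}$.

Part (ii) is trivial if $k\ge n$. If it failed for some $k<n$, we would have $x\notin A_k$, $1+D_k(x)\le3|x|$ and, by (3), $G_k(x)\ge1$. Lemma 4.3 would then give $k-m\le6\Lambda|x|$, a contradiction. ∎

### 4.4. Proof of Theorem 1

Take $\varepsilon=1/4$. Almost surely, for all large $n$, the event $\mathcal L_n$ occurs, (1) and (7) hold, and all reconstructions are balanced.

Let $E$ be a reconstruction of $A_m$. By Corollary 4.4(i), every good $x\in E\setminus A_m$ satisfies
$$m<t(x)\le m+Cn^{5/6}\log n .$$
Since $|E|=|A_m|$,
$$|E\triangle A_m|=2|E\setminus A_m|\le2n^{1-c'}+Cn^{5/6}\log n .$$
Any $\gamma<\min(c',1/6)$ will do. ∎

### 4.5. Proof of Theorem 2

We work on the same event. By (1) there is a finite random $Z$ such that $R_k\le Ck^{2/3}+Z$ for all $k$. For $x\in E$, Corollary 4.4(ii) with the smallest admissible $k$ gives
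$$|x|\le C\big(m^{2/3}+(\Lambda|x|)^{2/3}+Z+1\big).$$
For large $n$ it follows that $E$, as well as $A_m$, lies in the disc of radius $\rho=C(m^{2/3}+\Lambda^2)$ about the origin.

Next, let
$$f=U_E-U_{A_m}=U_{A_n\setminus A_m}-U_{A_n\setminus E}.$$
This function is bounded, subharmonic off $A_m$ and superharmonic off $E$. By recurrence, it attains its maximum at some $y\in A_m$ and its minimum at some $x\in E$. Both sets are balanced, so
$$f(y)-f(x)\le2\Lambda(1+|x-y|).$$
Since $f$ vanishes at infinity, $\|f\|_\infty\le C\Lambda\rho$.

The function $\psi=\varphi((\cdot-z)/r)$ satisfies $\sum|\Delta\psi|\le C_\varphi$. Summation by parts gives
$$\Big|\sum_E\psi-\sum_{A_m}\psi\Big|=\Big|\sum f\,\Delta\psi\Big|\le C_\varphi\Lambda\rho ,$$
as required. ∎

### 4.6. Proof of Theorem 3

**(a)** Let $(A'_k)_{k\le n}$ be a second history, drawn independently from the conditional law given $A_n$. It is again a DLA process, and we mark its quantities with primes. Put $\eta=\min(\varepsilon/2,1/4)$ and $L=\lceil n^{9/10}\rceil$.

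With probability tending to one, both histories satisfy $\mathcal L_n$, (1), and (7) with parameter $\eta$. In particular all the sets $A_m$ and $A'_m$ are balanced. Let $x$ be $\eta$-good for both histories, with arrival times $t$ and $t'$. Applying Corollary 4.4(i) in both directions gives, for large $n$,
$$|t-t'|\le3\Lambda\big(\max(R_t,R'_{t'})+1\big)^{1+\eta}\le L. \tag{8}$$
Since $L>6\Lambda R_n$, Corollary 4.4(ii) with $E=A'_{t'}$ gives
$$R'_{t'}\le C_0(R_{(t+2L)\wedge n}+1).$$

Along each residue class modulo $2L$, the radius can double at most $\log_2n$ times. So $R_{(t+2L)\wedge n}\le2R_t$ for all but $o(n)$ values of $t$. For these $t$, provided $t\ge\sqrt n$, inequality (8) and the bound $R_t\ge c\sqrt t$ give
$$|t-t'|\le CR_t^{1+\eta}\log n\le R_t^{1+\varepsilon}.$$
Thus the guess $t'$ makes $o(n)$ errors in expectation. To obtain a deterministic estimator, choose for each value of $A_n$ a history that minimizes the conditional expected number of errors.

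**(b)** Write $\rho_k=R_k+1\ge R_{k+1}$. Lawler's theorem [Law93] implies that, for each $\delta>0$,
$$\mathcal H_B(\{x:\mathcal H_B(x)>R^{-1+\delta}\})\to0$$
uniformly over connected sets $B\ni0$ of radius $R\to\infty$. So the expected number of $k<n$ with $\mathcal H_k(a_{k+1})>\rho_k^{-1+\varepsilon/2}$ is $o(n)$.

Fix an estimator $T$ and a connected set $S\ni0$ with $n+1$ sites. Call $k\in[\sqrt n,n)$ an *$S$-hit* if
$$a_{k+1}\in S,\qquad|T(S,a_{k+1})-k-1|\le\rho_k^{1-\varepsilon},\qquad\mathcal H_k(a_{k+1})\le\rho_k^{-1+\varepsilon/2}.$$
For these $k$ we have $\rho_k\ge\rho:=cn^{1/4}$. The conditional probabilities of an $S$-hit, given the past, therefore add up to at most
$$\sum_{x\in S}\sum_k\max\big(\rho,\ |T(S,x)-k-1|^{1/(1-\varepsilon)}\big)^{-1+\varepsilon/2}\le Cn\rho^{-\varepsilon/2}\le Cn^{1-\varepsilon/8}.$$

Fix $\delta>0$. By the Chernoff bound for adapted indicators, the probability of at least $\delta n$ $S$-hits is at most $(Cn^{-\varepsilon/8}/\delta)^{\delta n}$. There are at most $C^n$ choices of $S$. So with probability tending to one, every $S$, and in particular $S=A_n$, has fewer than $\delta n$ hits. Since $\delta$ is arbitrary, (b) follows. ∎

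## 5. A discrete Makarov estimate

We now prove Theorem 4, in three steps.

1. We find a set that carries most of the Brownian harmonic measure and is almost one-dimensional on every scale.
2. We show, by a coupling, that a small neighbourhood of this set carries most of $\mathcal H_B$.
3. We bound the sum of $D_B$ over that neighbourhood using effective conductance.

Throughout, $\delta=\varepsilon/7$, and we may assume that $R$ is large. Let $K$ be the union of the closed unit squares centred at the points of $B$. Let $\omega$ be the Brownian harmonic measure of $K$ from infinity.

### 5.1. The continuous estimate

**Lemma 5.1.** *There is a compact $\Gamma\subset K$ with $\omega(\Gamma)\ge1-CR^{-c}$ which, for every $s\in[1,R]$, can be covered by $CR^{1+4\delta}/s$ discs of radius $s$.*

*Proof.* Let $\Phi$ map $\{|z|>1\}$ conformally onto the unbounded component of $\mathbb C\setminus K$, fixing infinity. Then $|\Phi'(\infty)|\le R+1$. The map extends continuously to the unit circle, and $\omega$ is the law of $\Phi(\zeta)$ for $\zeta$ uniform on the circle.

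The function $g(z)=\log(\Phi'(1/z)/\Phi'(\infty))$ is analytic in the unit disc, with $g(0)=0$. By Koebe's distortion theorem, $(1-|z|^2)|g'(z)|\le b$ for an absolute constant $b$. For such functions, Makarov's inequality [Pom92, Theorem 8.9] states that
$$\mathbb E|g(r\zeta)|^{2p}\le p!\,b^{2p}\Big(\log\frac1{1-r^2}\Big)^p,\qquad 0<r<1,\quad p=0,1,2,\dots$$
Take $r=(1+2^{-j})^{-1}$ with $j\ge0$, so that the logarithm is at most $j+1$. Summing over $p$ gives
$$\mathbb E\exp\Big(\frac{|g(r\zeta)|^2}{2b^2(j+1)}\Big)\le2 .$$
Since $\log(2^jR)\ge(j+1)/2$, Markov's inequality yields
$$\mathbb P\big(|g(r\zeta)|>\delta\log(2^jR)\big)\le2(2^jR)^{-c}.$$

Let $J$ be the closed set of those $\zeta$ for which
$$|\Phi'((1+2^{-j})\zeta)|\le(R+1)(2^jR)^\delta\qquad\text{for all }j\ge0 .$$
By a union bound, $J$ has probability at least $1-CR^{-c}$. Put $\Gamma=\Phi(J)$.

For $\zeta\in J$ and $0<h\le1$, the bound on $g'$ gives $|\Phi'((1+h)\xi)|\le CR^{1+\delta}h^{-\delta}$ whenever $|\xi|=1$ and $|\xi-\zeta|\le h$. Suppose $\zeta,\zeta'\in J$ lie in an arc of length $h$. Integrating along two radial segments and along the circle of radius $1+h$, we get
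$$|\Phi(\zeta)-\Phi(\zeta')|\le CR^{1+\delta}h^{1-\delta}.$$
For $h=sR^{-1-4\delta}\ge R^{-2}$, the right hand side is at most $CsR^{-\delta}\le s$. It remains to cut the circle into $\lceil2\pi/h\rceil$ arcs of length at most $h$. ∎

### 5.2. From continuous to discrete

Let $Y$ be the set of points of $B$ within distance $R^\delta$ of $\Gamma$. By Lemma 5.1,
$$\text{for every }s\in[1,R],\ Y\text{ is covered by }CR^{1+6\delta}/s\text{ discs of radius }s. \tag{9}$$

**Lemma 5.2.** $\mathcal H_B(B\setminus Y)\le CR^{-c}$.

*Proof.* Let $z=(\lceil R^2\rceil,0)$. By Harnack's inequality, the hitting distributions from $z$ and from infinity agree up to constant factors, both for the walk and for Brownian motion. So we may start both processes at $z$.

Put $N=\lceil\exp(R^{\delta/4})\rceil$. By the Komlós–Major–Tusnády theorem [LL10, Chapter 7], we can couple the walk with a Brownian motion $X$ of covariance $\frac12I$ so that, with probability at least $1-C/N$,
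$$\sup_{t\le N}|S_{\lfloor t\rfloor}-X_t|\le C\log N\le R^{\delta/2}.$$

Let $\tau$ be the time at which the walk hits $B$, and $\tau'$ the time at which $X$ hits $K$. By optional stopping for $\mathfrak a$, the walk reaches radius $N^{1/4}$ before the origin with probability at most $C\log R/\log N$. It stays inside that radius until time $N$ with probability at most $CN^{-1/2}$. Hence $\mathbb P(\tau>N)\le CR^{-c}$.

Let $\sigma$ and $\sigma'$ be the first times at which the two processes come within $2R^{\delta/2}$ of $B$ and $K$ respectively. We use the Beurling estimate: a process started within distance $r\ge1$ of a connected set of diameter at least $4s$ travels distance $s$ before hitting the set with probability at most $C(r/s)^{1/2}$. For the walk this is due to Kesten [Kes87b]; see also [LL10, Section 6.8].

Apply this with the strong Markov property, to each process separately. Outside an event of probability $CR^{-\delta/4}$, both $S[\sigma,\tau]$ and $X[\sigma',\tau']$ have diameter at most $R^\delta/4$.

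Suppose none of the exceptional events above occurs. At time $\tau\wedge\tau'$ one process is on its target and the other is within $R^{\delta/2}$ of it. This time therefore lies in both $[\sigma,\tau]$ and $[\sigma',\tau']$, and so $|S_\tau-X_{\tau'}|\le R^\delta$. Thus $X_{\tau'}\in\Gamma$ implies $S_\tau\in Y$, and Lemma 5.1 finishes the proof. ∎

### 5.3. Completion of the proof of Theorem 4

Let $Q$ be a disc of radius $s\ge1$, and let $3Q$ be the concentric disc of radius $3s$. Suppose $x\in B\cap Q$ and $|S_{\tau_B^+}-x|>4s$. Then the walk from $x$ leaves $3Q$ before it returns to $B\cap Q$. Therefore
$$\sum_{x\in B\cap Q}\mathbf P^x\big(|S_{\tau_B^+}-x|>4s\big)\le\tfrac14\,\mathcal C_{\rm eff}\big(B\cap Q\leftrightarrow(3Q)^c\big)\le C .$$
The last bound is Dirichlet's principle, applied to a function equal to $1$ on $Q$ and to $0$ off $3Q$, with gradient at most $1/s$.

Now sum over the discs in (9), and over $s=1,2,4,\dots$ up to $R$. Since $|S_{\tau_B^+}-x|\le2R$ for $x\in B$,
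$$\sum_{x\in Y}\big(1+D_B(x)\big)\le5|Y|+\sum_s8s\cdot\frac{CR^{1+6\delta}}{s}\le CR^{1+6\delta}\log R .$$
The points $x\in Y$ with $\mathcal H_B(x)<R^{-1-\varepsilon}(1+D_B(x))$ thus have total harmonic measure at most $CR^{-\delta}\log R$. Together with Lemma 5.2, this proves Theorem 4. ∎

## Appendix A. Growth rate in a wedge

Here we prove Theorem 5. Write $W=W_{\theta_1,\theta_2}$. Walks, neighbours and harmonic measure now refer to $W$, and constants may depend on $W$. Harmonic measure from infinity exists by [PRZ18, Theorem 3].

Far from the origin, every vertex of $W$ is a bounded number of steps from a vertex at distance at least $2$ from the walls. So a curve in that part of the sector, with endpoints in $W$, can be followed within bounded distance by a path in $W$. In particular $W$ has a unique infinite component. If the origin is not in it, we start the DLA from any vertex that is.

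Let $\sigma_R=\inf\{n:|a_n|\ge R\}$. The next lemma is the wedge analogue of the capacity estimate in [LS23].

**Lemma A.1.** *For all large $R$ and every possible history,*
$$\sum_{\sigma_R\le k<\sigma_{2R}}\mathcal H_k(a_{k+1})^2\le C .$$

*Proof.* Take $N>5R$, and merge all vertices of norm at least $N$ into one vertex $\partial$. For a finite set $B$, let $v_B$ be the voltage of the unit current from $\partial$ to $B$, normalized to vanish on $B$. The current entering $x\in B$ is
$$h_B(x)=\sum_{y\sim x}v_B(y),$$
and $h_B$ is the hitting distribution of $B$ from $\partial$.

We have $h_B\to\mathcal H_B$ as $N\to\infty$. Indeed, the walk from $\partial$ must cross any fixed large circle. From there, by recurrence, it hits $B$ before $\partial$ with probability tending to one. So limit points of $h_B$ are averages of hitting distributions from arbitrarily distant vertices.

*Step 1: telescoping.* Let $\mathcal E$ be the Dirichlet form with unit conductances. For every function $f$,
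$$\mathcal E(v_B,f)=f(\partial)-\sum_xh_B(x)f(x).$$
For $B\subset B'$ this gives
$$\mathcal E(v_B-v_{B'},v_B-v_{B'})=v_B(\partial)-v_{B'}(\partial)=\sum_xh_{B'}(x)v_B(x). \tag{10}$$
Take $B=\overline A_k$, $B'=\overline A_{k+1}$ and $x=a_{k+1}$. Then $v_B(x)=0$, and $v_{B'}$ vanishes at $x$ and at its neighbours. Keeping only the edges at $x$ in (10), we obtain
$$h_B(x)^2\le4\sum_{y\sim x}v_B(y)^2\le4\big(v_B(\partial)-v_{B'}(\partial)\big).$$
Sum over $k$ and use (10) again. It remains to show that $v=v_{\overline A_{\sigma_R}}$ satisfies $v(z)\le C$ for $|z|\le3R$, uniformly in $N$.

*Step 2: the voltage is bounded.* Let $M=v(z)$, which we may assume positive. By the maximum principle there is a path $\pi$ from $z$ to $\partial$ on which $v\ge M$. The function $f=\min(v,M)$ satisfies
$$\mathcal E(f,f)\le\mathcal E(v,f)=M .$$

Let $\theta(r)$ increase linearly from $\theta_1$ to $\theta_2$ as $r$ runs over $[R/2,R]$. For each integer $r$ in this interval, build a curve in three pieces:

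* Start at a point of $A_{\sigma_R}$ of norm $r+O(1)$, and follow a circular arc to the angle $\theta(r)$.
* Move radially to radius $r+3R+O(1)$.
* Follow a circular arc to a vertex of $\pi$.

Replace these curves by paths in $W$. Each has length at most $CR$, and each edge lies on at most $C$ of them. Along each path $f$ rises from $0$ to $M$. Applying Cauchy–Schwarz on each path and summing gives
$$cRM^2\le CR\,\mathcal E(f,f)\le CRM .$$
Hence $M\le C$. ∎

*Proof of Theorem 5.* Call step $k$ *slow* if $\mathcal H_k(a_{k+1})\le C_2R^{-1/2}$. By Lemma A.1 we can fix $C_2$ so that at most $R/4$ of the steps in $[\sigma_R,\sigma_{2R})$ are not slow.

Starting from $a_{\sigma_{2R}}$, repeatedly move to a neighbour that was attached earlier. For large $R$, the first $\lfloor3R/4\rfloor$ sites of this path were all attached after time $\sigma_R$. At least $q=\lfloor R/3\rfloor$ of them were attached by slow steps.

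There are at most $CR^28^R$ ways to choose the path together with $q$ of its sites. The probability that $q$ given sites are attached by slow steps at $q$ given times is at most $(C_2R^{-1/2})^q$. Therefore, for $T=\lfloor cR^{3/2}\rfloor$ with $c$ small and $R$ large,
$$\mathbb P(\sigma_{2R}\le T)\le CR^28^R\binom Tq\big(C_2R^{-1/2}\big)^q\le e^{-R}.$$
By the Borel–Cantelli lemma, almost surely $\sigma_{2R}>cR^{3/2}$ for all large integers $R$, and the theorem follows. ∎
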